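\documentclass[leqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\si{{\sigma}}
\def\om{\omega}
\def\O{\mathcal O}
\def\HH{\mathcal H}
\def\TT{\mathcal T}
\def\m{{\mathbf m}}
\def\sob{s_{\rm sob}}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\RE}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Optimal loss of regularity for NLS]{Optimal loss of regularity for energy-supercritical nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every smooth, defocusing, energy-supercritical power, we construct smooth solutions of the nonlinear Schr\"odinger equation whose data tend to zero in all Sobolev spaces below the scaling index, and which become unbounded, in vanishing time, in every $H^k$ with $k>1$. When the norm of the data controls the energy, no larger loss is possible. As a consequence, the same loss affects every weak solution issued from a generic datum. The proof builds an almost lossless energy cascade out of collisions of WKB beams. The cascade is unstable, and is realized by adding very small high-frequency waves to the data.
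\end{abstract}

\maketitle

\section{Introduction}

Let $\si\ge1$ be an integer. This paper deals with the defocusing equation
\begin{equation}\label{eq:nls}
 i\d_t\psi+\frac12\Delta\psi=|\psi|^{2\si}\psi,\quad x\in\R^n\quad;\quad\psi_{\mid t=0}=\varphi .
\end{equation}
Smooth solutions conserve the mass $\|\psi\|_{L^2}^2$ and the energy
\[
 \mathcal E(\psi)=\frac12\|\nabla\psi\|_{L^2}^2+\frac1{\si+1}\|\psi\|_{L^{2\si+2}}^{2\si+2}.
\]
The scaling index, and the index from which $H^s\subset L^{2\si+2}$, are
\[
 s_c=\frac n2-\frac1\si\quad;\quad \sob=\frac{n\si}{2\si+2}.
\]
We assume that the equation is energy-supercritical: $s_c>1$, that is, $n\ge3$ and $\si>2/(n-2)$. Then $1<\sob<s_c$.

Local well-posedness holds in $H^s$ for $s\ge s_c$ \cite{CW}, and fails by norm inflation for $0<s<s_c$ \cite{CCT}. T.~Alazard and R.~Carles \cite{AC} showed that derivatives are actually lost (see also \cite{Ca,Th}): data tending to zero in $H^s$ can produce, in vanishing time, weak solutions which are unbounded in $H^k$ for
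\begin{equation}\label{eq:AC}
 k>\frac{s}{1+\si(s_c-s)}.
\end{equation}
For $\sob\le s<s_c$, this is the exponent found by G.~Lebeau \cite{Le} for the wave equation. It increases from $1$ to $s_c$ over that interval, so the loss that it describes disappears as $s\to s_c$. We show that the true exponent is equal to $1$ on the whole interval.

\begin{theorem}\label{theo:main}
Let $n\ge3$ and let $\si>2/(n-2)$ be an integer. There exist $\varphi_j\in\mathcal S(\R^n)$, times $0<t_j\to0$, and solutions $\psi_j\in C([0,t_j];H^\infty)$ of \eqref{eq:nls} with data $\varphi_j$, such that
\[
 \|\varphi_j\|_{H^s}\to0\quad\forall s<s_c\quad;\quad
 \|\psi_j(t_j)\|_{H^k}\to+\infty\quad\forall k>1 .
\]
\end{theorem}

Both ranges are optimal. The conservation laws give $\|\psi_j(t_j)\|_{H^1}\to0$, and data which are small in $H^{s_c}$ yield solutions which are small in $H^{s_c}$.

Since the solutions are smooth, we can pass to a fixed datum, as in \cite{Le}. By a weak solution we mean a distributional solution in $C(\R;L^2)\cap C_w(\R;H^1\cap L^{2\si+2})$ which conserves the mass and satisfies $\mathcal E(\psi(t))\le\mathcal E(\varphi)$. Such solutions exist for all data in $H^1\cap L^{2\si+2}$ \cite{GV}.

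\begin{corollary}\label{cor:fixed}
Let $X$ be $H^s(\R^n)$ with $\sob\le s<s_c$, or the Fr\'echet space $\bigcap_{s<s_c}H^s(\R^n)$. For all $\varphi$ in a dense $G_\delta$ subset of $X$, there are times $0<t_j\to0$ such that every weak solution of \eqref{eq:nls} satisfies $\|\psi(t_j)\|_{H^k}\to+\infty$ for all $k>1$ (infinite norms being allowed).
\end{corollary}

Let us compare with the results obtained after \cite{AC}. R.~Carles and L.~Gassot \cite{CG} proved loss of regularity near any datum, and for regularizations of a dense set of data, when $s\le2$; their exponent is still \eqref{eq:AC}. F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel \cite{MRRS} constructed imploding solutions for $(n,\si)=(5,4)$, $(6,2)$, $(8,1)$, $(9,1)$, which blow up in $H^k$ for some $k\in(1,s_c)$. After rescaling, this improves \eqref{eq:AC} for these four pairs and $s$ close to $s_c$. Self-similar blow-up, with divergence of the critical norm, was recently obtained in \cite{BCGS} for three pairs, in dimensions three, four and five. We use no blow-up solution.

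\smallbreak
To reach every $k>1$, energy has to be carried to arbitrarily high frequencies almost without loss. The main step multiplies the frequency by a large number $K$, and retains a fraction of the energy which \emph{does not depend on $K$}. Its output is a rescaled copy of its input, so it can be repeated.

This step is made of collisions. Two crossing beams amplify, from a negligible seed, any pair of beams whose velocities complete theirs into a rectangle. If the phases are curved, the resonance is transient, and almost all of the weaker beam can be converted. Beams then behave like hard spheres whose scattering angles we are free to choose. We cut the incoming beams into about $K^2$ pieces, and use these to accelerate a bounded number of pieces to speed $K$. The fast pieces are then focused. This yields an approximate solution, whose instabilities are far too strong for Gronwall's lemma. They are neutralized in \S\ref{sec:reduc}.

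Several ideas come from elsewhere. Resonant rectangles drive the cascade of \cite{CKSTT} on the torus; see \cite{CDS} for the associated geometric optics. The plan of a machine which reproduces itself at a smaller scale is that of T.~Tao \cite{Tao}, and the acceleration mechanism is Fermi's \cite{Fe}. Both the amplification of negligible seeds and the use of a complex amplitude with a nonlinear phase appear in the work of E.~Grenier \cite{Gr00,Gr98}. Slow passage through a resonance is classical in finite dimension \cite{AKN}, and is treated by matched expansions for dispersive waves in \cite{GKT}. Quadratic interactions of oscillations are used as controls in \cite{AS}.

\section{Reduction of the problem}\label{sec:reduc}

For $\gamma\ge0$, set
\[
 F_\gamma(U)=i\d_tU+\frac12\Delta U-|U|^{2\si}U-\gamma|U|^{2\si-2}U .
\]
The norms $C^m$ below involve both variables $t$ and $x$. Most of the paper is devoted to the following statement.

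\begin{theorem}\label{theo:app}
Let $0<s<s_c$, $1<k<2$ and $m\in\mathbb N$. There exists $p\ge1$ such that for every $M$, and every sufficiently large $\lambda$, there is $T\in[\lambda^{-p},\lambda^{-1}]$ with the following property. For all $\gamma\in[0,1/\lambda]$, one can find $U\in C^\infty([0,T]\times\R^n)$, supported in $\{|x|\le1\}$, with
\[
 \|U\|_{C^m}\le\lambda^p,\quad\|F_\gamma(U)\|_{C^m}\le\lambda^{-M},\quad
 \|U(0)\|_{H^s}\le\lambda^{-1},\quad\|U(T)\|_{H^k}\ge\lambda .
\]
\end{theorem}

No stability property of $U$ is needed to turn it into an exact solution.

\begin{proposition}\label{prop:shadow}
Let $a>n/2$ be an integer. There exist $m$ and $M$ such that for $\Lambda$ large and $T\in[1/\Lambda,1]$, there is $\gamma\in(0,1/\Lambda]$ with the following property. If $U$ is smooth on $[0,T]\times\R^n$, supported in $\{|x|\le1\}$, and
\[
 \|U\|_{C^m}\le\Lambda\quad;\quad\|F_\gamma(U)\|_{C^m}\le\Lambda^{-M},
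\]
then \eqref{eq:nls} has a solution $\psi\in C([0,T];H^\infty)$, with $\psi(0)\in\mathcal S(\R^n)$, such that $\|\psi-U\|_{L^\infty([0,T];H^a)}\le1/\Lambda$.
\end{proposition}

Theorem~\ref{theo:main} follows by taking $\Lambda=\lambda^p$, along sequences $s_j\uparrow s_c$ and $k_j\downarrow1$.

\begin{proof}
In this proof, $X\lesssim Y$ means $X\le\Lambda^CY$ with $C=C(n,\si,a)$. We use a frequency $N$ and an amplitude $\eps=N^{-l}$. The integer $l=l(n,\si,a)$ is chosen first, then $m$; next $N$ is taken to be a large power of $\Lambda$, and finally $M$ is such that $\Lambda^{-M}\le\eps^2/N$. Let $\HH$ be $H^a$ with the norm $\sum_{|\alpha|\le a}N^{-|\alpha|}\|\d^\alpha f\|_{L^2}$.

Denote by $\mathcal G$ the inverse of $i\d_t+\frac12\Delta$ on $[0,T]$ with zero initial data. We recall the local smoothing estimate \cite{CS}: for $\chi\in C_0^\infty(\R^n)$ and $\theta\in\R$,
\begin{equation}\label{eq:smooth}
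 \|\chi\mathcal GG\|_{L^2H^{\theta+1/2}}\le C\|G\|_{L^1H^\theta}.
\end{equation}
Since $\|e^{i\xi\cdot x}G\|_{H^{-1/2}}\le C|\xi|^{-1/2}\|G\|_{H^1}$, it implies, for $j\in\mathbb N$,
\begin{equation}\label{eq:smooth2}
 \|\chi e^{-i\xi\cdot x}\mathcal G(e^{i\xi\cdot x}G)\|_{L^2H^j}\le C|\xi|^{-1/2}\|G\|_{L^1H^{j+1}}.
\end{equation}
The linearization of the nonlinearity at $U$ is
\[
 \mathcal Vw=|U|^{2\si}w+Q\RE(\overline Uw),\quad\text{where }Q=2\si|U|^{2\si-2}U .
\]

\emph{Step 1: removing finitely many modes.} Let $P=i\d_t+\frac12\Delta-|U|^{2\si}$. The potential is real, so the $L^2$ estimate and an induction on the number of derivatives give $\|P^{-1}G\|_{L^\infty\HH}\lesssim\|G\|_{L^2\HH}$. By \eqref{eq:smooth} and the equation, $f=\RE(\overline UP^{-1}G)$ satisfies
\[
 \|\langle D\rangle^{1/2}f\|_{L^2\HH}+\|\langle D\rangle^{-2}\d_tf\|_{L^2\HH}\lesssim\|G\|_{L^2\HH}.
\]
Expand $f$ on $[0,T]\times[-\pi,\pi]^n$ in the orthogonal basis $\cos(\pi jt/T)e^{i\zeta\cdot x}$, with $j\in\mathbb N$ and $\zeta\in(\Z+\frac12)^n$. Let $\Pi$ retain the terms with $|\zeta|\le R$ and $j/T\le R^3$. Then $\|Q(1-\Pi)f\|_{L^2\HH}\lesssim R^{-1/2}\|G\|_{L^2\HH}$. For a suitable $R\lesssim1$, a Neumann series therefore solves
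\begin{equation}\label{eq:controlled}
 Pw=Q(1-\Pi)\RE(\overline Uw)+G,\quad w(0)=0,\quad\text{with }\|w\|_{L^\infty\HH}\lesssim\|G\|_{L^2\HH}.
\end{equation}
We can write
\begin{equation}\label{eq:z}
 -\Pi\RE(\overline Uw)=(\si+1)\RE\sum_{j=1}^Jz_j(w)e^{i(\zeta_j\cdot x-\om_jt)} .
\end{equation}
Here $J,\zeta_j,\om_j$ do not depend on $U$, they are $\lesssim1$ in size, and $|\zeta_j|\ge1/2$. The $z_j$ are $\R$-linear, with $|z_j(w)|\lesssim\|w\|_{L^\infty\HH}$.

\emph{Step 2: fast waves.} Let $N/2\le|\xi|\lesssim N$ and $z\in\C$. Let $\chi\in C_0^\infty$ be equal to $1$ near the unit ball, and set
\[
 b^0=ze^{it\Delta/2}\big(e^{i\xi\cdot x}\chi(x/N^2)\big),\quad b^{j+1}=\mathcal G\mathcal Vb^j,\quad b[\xi,z]=\sum_{j=0}^{2l+2}b^j .
\]
On the unit ball, $b^0=ze^{i(\xi\cdot x-|\xi|^2t/2)}(1+r)$, where $r$ and its spatial derivatives are $\lesssim1/N$. For $j\ge1$, we have $b^j=\sum_\pm e^{\pm i\xi\cdot x}\alpha^j_\pm$, and by \eqref{eq:smooth2},
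\[
 \|\alpha_\pm^j\|_{L^\infty H^a}\lesssim|z|\quad;\quad\|\chi\alpha^j_\pm\|_{L^2H^a}\lesssim N^{-j/2}|z| .
\]
In particular, $(i\d_t+\frac12\Delta-\mathcal V)b[\xi,z]=-\mathcal Vb^{2l+2}$ is $\lesssim|z|\eps/N$ in $L^2\HH$.

\emph{Step 3: the fixed point.} Choose $\xi_j$ with $|\xi_j|=jN$ and $\xi_j\cdot\zeta_j+|\zeta_j|^2/2=\om_j$. Set
\[
 b=\sum_{j=1}^J\big(b[\xi_j,1]+b[\xi_j+\zeta_j,z_j]\big),\quad\gamma=\si(\si+1)J\eps^2,\quad\psi=U+\eps b+\eps^2W .
\]
Then \eqref{eq:nls} reads
\[
 \Big(i\d_t+\frac12\Delta-\mathcal V\Big)W=\frac{\si+1}2Q\,(|b|^2-J)+Q_1b^2+Q_2\overline b^2+G_0,
\]
where $Q_1,Q_2$ are homogeneous polynomials of degree $2\si-1$ in $(U,\overline U)$. The term $G_0$ gathers $\eps^{-2}F_\gamma(U)$, the errors of Step~2 divided by $\eps$, and polynomial terms carrying a factor $\eps$. We have $\|b\|_{L^\infty\HH}\lesssim N^n$, and $\HH$ is an algebra with constant $CN^{n/2}$. So for $l$ large, $G_0\lesssim1/N$ in $L^2\HH$ whenever $|z|+\|W\|_{L^\infty\HH}\lesssim1$.

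In the quadratic terms, replace $b$ by the corresponding sum of plane waves. The error is $\lesssim N^{-1/2}$ in $L^2\HH$, and the right-hand side becomes
\[
 (\si+1)Q\RE\sum_jz_je^{i(\zeta_j\cdot x-\om_jt)}+G_1+G_2,\qquad\|G_2\|_{L^2\HH}\lesssim N^{-1/2}+|z|^2 .
\]
Here $G_1=G_1(z)$ is a sum of $\lesssim1$ terms $e^{i\xi\cdot x}\alpha$, with $N/2\le|\xi|\lesssim N$ and $\|\alpha\|_{L^\infty H^{a+1}}\lesssim1$. Hence $\|\mathcal GG_1\|_{L^\infty\HH}\lesssim1$, and $\|\mathcal V\mathcal GG_1\|_{L^2\HH}\lesssim N^{-1/2}$ by \eqref{eq:smooth2}.

Put $W=\mathcal GG_1+w$ and $z_j=z_j(w)$. By \eqref{eq:z}, the equation for $w$ is \eqref{eq:controlled} with $G=G_2+\mathcal V\mathcal GG_1$. On the ball $\|w\|_{L^\infty\HH}\le N^{-1/3}$, this polynomial function of $w$ has size $\lesssim N^{-1/2}$ and Lipschitz constant $\lesssim N^{-1/3}$. The contraction principle applies, and $\|\psi-U\|_{L^\infty H^a}\lesssim\eps N^{a+n}$. Finally $\psi(0)=U(0)+\eps b(0)\in\mathcal S$ and $\psi$ is bounded, so $\psi$ is smooth.
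\end{proof}

\section{The limiting system}\label{sec:ode}

During a collision, the amplitudes of the four beams are governed by
\begin{equation}\label{eq:ode}
 i\frac{da_j}{d\tau}=\frac{\d}{\d\overline a_j}\Big(\mathcal P(a)-\frac{\kappa\tau}A|a_4|^2\Big),\quad1\le j\le4,
\end{equation}
where $\kappa\ne0$ is fixed, $A$ is large, and
\[
 \mathcal P(a)=\frac1{\si+1}\int_{[0,2\pi]^2}\big|a_1e^{i\theta_1}+a_2e^{i\theta_2}+a_3+a_4e^{i(\theta_1+\theta_2)}\big|^{2\si+2}\frac{d\theta}{4\pi^2}.
\]
The quantities $|a_1|^2+|a_3|^2$, $|a_2|^2+|a_3|^2$ and $|a_3|^2-|a_4|^2$ are conserved, and generate three phase symmetries. We measure a variation $y\in\C^4$ of a solution by
\[
 |y|_\tau=|y_1|+|y_2|+\frac{|y_3|+|y_4|}{|a_3(\tau)|}.
\]

\begin{lemma}\label{lem:ode}
There exists $\delta_0=\delta_0(\si)\in(0,1)$ such that the following holds whenever $0<\rho_3<\rho_2<\delta_0\rho_1$. There are $\tau_0,\theta_0\in\R$, $0<\beta_1<\beta_2$, and a neighborhood of $(\sqrt{\rho_1},\sqrt{\rho_2})$ in $\C^2$, such that for $p$ in this neighborhood and $\beta\in[\beta_1,\beta_2]$, the solution of \eqref{eq:ode} with
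\[
 a(A\tau_0)=\big(p_1,p_2,e^{-A\beta},e^{-A\beta+i\theta_0}\big)
\]
satisfies, uniformly as $A\to\infty$:
\begin{enumerate}
\item if $\beta=\beta_1$, then $|a_3(\tau)|^2\ge\rho_3$ for $\tau\ge A^2$;
\item if $\beta=\beta_2$, then $|a_3(\tau)|\le e^{-A\beta_1}$ for $\tau\ge A\tau_0$;
\item the solutions of the linearized equation obey $|y(\tau)|_\tau\le e^{o(A)}(1+\tau^2)|y(\tau')|_{\tau'}$ for $A\tau_0\le\tau'\le\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the phase portrait.} We have $|a_3|=|a_4|=:r$. By scaling, assume $|a_1|^2+r^2=1$ and $|a_2|^2+r^2=\delta^2$, with $\delta$ small. Set
\[
 I=r^2/\delta^2,\quad\theta=\arg(a_1a_2\overline a_3\overline a_4),\quad f(I)=I\sqrt{1-I},\quad X=f(I)\cos\theta .
\]
The function $\mathcal P$ is a real polynomial in the $|a_j|^2$ and $\RE(a_1a_2\overline a_3\overline a_4)$. Its only term which is cubic in $(a_2,a_3,a_4)$ is a positive multiple of $|a_1|^{2\si-2}\RE(a_1a_2\overline a_3\overline a_4)$. So, up to a constant factor, and possibly after shifting $\theta$ by $\pi$, the motion of $(I,\theta)$ has the Hamiltonian
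\[
 E=\om I+X+\delta\mathcal R(I,X).
\]
Here $\mathcal R(0,0)=0$, $\mathcal R$ is bounded in $C^2$ uniformly in $\delta$, and $\om$ is an increasing affine function of $\tau/A$. Along the motion,
\begin{equation}\label{eq:monotone}
 dE/d\om=I\ge0 .
\end{equation}
The circle $I=1$ is a single regular point of the reduced phase space. Near $I=0$, which we call the origin, $E$ is a smooth even function of $\sqrt Ie^{i\theta/2}$.

For $\delta$ small we have $\d_XE>0$. Since $-f''\ge c(1+f'^2)$, the function $E_+(I)=E(I,f(I))$ has a negative second derivative, and $E_-(I)=E(I,-f(I))$ has a positive one. Thus, for frozen $\om$, the level sets of $E$ are connected, and those with $E\ne0$ are periodic orbits or nondegenerate extrema. The origin is a saddle when $E_-'(0)<0<E_+'(0)$, that is, for $\om$ in an interval $(\om_-,\om_+)$. In that case $\{E=0\}$ is a homoclinic loop, and we denote by $\nu(\om)>0$ the growth rate at the saddle. For other values of $\om$, the origin is a strict global extremum, and we set $\nu(\om)=0$. The area of $\{E>0\}$ tends to zero as $\om\downarrow\om_-$.

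\emph{Step 2: leaving the saddle.} Choose $\tau_0$ so that the initial value $\om_0$ of $\om$ lies in $(\om_-,\om_+)$. Choose $\theta_0$ so that the datum with $p=(\sqrt{\rho_1},\sqrt{\rho_2})$ lies in the unstable direction. Suppose that $\om$ remains in a compact subset of $(\om_-,\om_+)$, and let $r_0$ be small. As long as $r\le r_0$, narrow cones around the unstable direction are invariant and attracting. So $r$ grows exponentially, and after a bounded time $\theta$ stays within $O(r_0)+o(1)$ of the unstable angle.

We claim that for small $e>0$,
\begin{equation}\label{eq:escape}
 E\ge e\text{ at most }CAe|\log e|+o(A)\text{ time units after $r$ reaches }r_0 .
\end{equation}
Indeed, $E$ is initially exponentially small. By \eqref{eq:monotone}, it gains $c/A$ in every unit time interval containing a time at which $r\ge r_0$. After $j$ such gains, $r^2\ge c'E\ge c''j/A$ at all later times. By hyperbolicity, the next stay in $\{r\le r_0\}$ lasts at most $C(1+|\log(j/A)|)$. Summing over $j\le CeA$ gives \eqref{eq:escape}.

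\emph{Step 3: proof of} (1). Normalize the total area to $1$, and let $\epsilon>0$. Take $\om_0$ close to $\om_-$, and then $\beta_1$ and $e$ small. By Step~2, $E$ reaches $e$ while $\{E>0\}$ has area at most $\epsilon$. From then on $E\ge e$. On a compact family of periodic orbits, the enclosed area varies by $O(1/A)$ over times $O(A)$ \cite[\S52]{Ar}. Hence the area of $\{E\ge E(\tau)\}$ stays below $2\epsilon$ until $\om$ reaches any fixed large value $\om_1$. At that time $E/\om\ge1-2\epsilon-C/\om_1$. Afterwards $I=E/\om+O(1/\om)$, and \eqref{eq:monotone} gives $d(E/\om)/d\om=O(\om^{-2})$. So $I\ge1-2\epsilon-C/\om_1$ for $\om\ge\om_1$.

\emph{Step 4: large $\om$, and proof of} (2). For $\om\ge\om_1$, perform four steps of Hamiltonian averaging with respect to the fast rotation of $a_4$. The change of variables is $O(1/\om)$-close to the identity. It commutes with the phase symmetries, in particular with $(a_3,a_4)\mapsto-(a_3,a_4)$, so it changes $r$ and $|\cdot|_\tau$ by bounded factors. The new Hamiltonian is $-\kappa\tau|a_4|^2/A$, plus a bounded smooth function of the $|a_j|^2$ and $\tau$, plus an invariant remainder $O(\om^{-4})$. Thus $|\dot r|\le C\om^{-4}r$. Since $|\dot r|\le Cr$ for $\om\le\om_1$, we get $r\le e^{CA}r(A\tau_0)$ at all times, and (2) follows.

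In the new variables, $Y=\sum_j|\RE(\overline a_jy_j)|$ and $Z=|y|_\tau$ satisfy
\[
 \dot Y\le C\om^{-4}Z\quad;\quad\dot Z\le CY+C\om^{-4}Z .
\]
So $Y+\om^{-2}Z$ grows at rate at most $C\om^{-2}$. The range $\om\ge\om_1$ therefore contributes a factor $C\om^2e^{CA/\om_1}$ to (3).

\emph{Step 5: bounded $\om$.} As $\om_1$ is arbitrary, it remains to obtain a factor $e^{o(A)}$ for $\om\le\om_1$. In the variables $(a_1,a_2,r,a_3/r,a_4/r)$, the flow extends continuously to $r=0$, and so does the linear equation for $(y_1,y_2,y_3/r,y_4/r)$. We thus work on a compact space.

Freeze $\om$. If $E\ne0$, then $|y|_\tau$ grows polynomially: the variations of the conserved quantities are constant, the reduced orbit is periodic or elliptic, and the variations of the three phases are obtained by integration. At $r=0$, the linear system is block triangular. The first block has polynomial growth. The second is, in a rotating frame, a constant system with exponents $\pm\nu$, divided by the modulus of one of its solutions. The exponential rate of $|y|_\tau$ is then at most $2\nu$, and it is zero at the unstable angle. On the homoclinic loop it is also at most $2\nu$.

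Fix $\epsilon>0$. The rate is less than $\epsilon$ on each of the compact sets
\[
 \mathcal K_1=\{r=0,\ \theta\text{ unstable},\ \nu\ge\epsilon/3\},\quad
 \mathcal K_2=\{\nu\le\epsilon/3\},\quad\mathcal K_3=\{E\ge e\}.
\]
So for each of their points there is a time $T\ge1$ over which the frozen propagator has norm less than $e^{\epsilon T}$. This persists in a neighborhood, and for the true system when $A$ is large. By compactness and concatenation, the propagator is bounded by $Ce^{\epsilon(\tau-\tau')}$ on any interval spent in $\mathcal K_2\cup\mathcal K_3$, or in a small neighborhood of $\mathcal K_1$. Choose $r_0$ according to this neighborhood, and then $e$. By Step~2, and because $E$ and $\om$ increase, these two cases cover all times except two intervals of total length at most $\epsilon A$. We obtain the bound $Ce^{C(\om_1)\epsilon A}$, with $\epsilon$ arbitrary.
\end{proof}

\section{Semi-classical analysis of a collision}\label{sec:wkb}

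We construct approximate solutions to
\begin{equation}\label{eq:semi}
 Lu:=i\d_tu+\frac{h^2}2\Delta u-\frac gh\big(|u|^{2\si}+\gamma|u|^{2\si-2}\big)u=0 .
\end{equation}
The parameters are tied to $\lambda\to\infty$ by
\[
 \lambda^{-p_0}\le h\le\lambda^{-1},\quad0\le\gamma\le\lambda^{-1},\quad g^2=A=A_0\log\lambda,\quad\mu=\lambda^{-1/100},\quad S_1=\lambda^{c}.
\]
All estimates are uniform in $h$ and $\gamma$. In the powers $S_1^C$ below, $C$ is an absolute constant, and $c>0$ is so small that $S_1^C\le\mu^{-1/6}$. We write $f=\O(\epsilon)$ if $|\d^\alpha f|\le C_\alpha\epsilon\mu^{-2|\alpha|}$ for all $\alpha$.

Fix $M$. An \emph{approximate solution} is a smooth $u$ with $|\d^\alpha Lu|\le C_\alpha\lambda^{-M}h^{-2|\alpha|}$. An error in an amplitude or a phase is \emph{negligible} if it has size $\lambda^{-M'}$ in the class under consideration, with $M'$ large in terms of $M$ and $p_0$. Every iteration below is stopped once its error is negligible. Two approximate solutions which differ negligibly on a strip of width at least $h^2$ are glued by a cut-off.

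A \emph{ray} is a line $x(t)=x_0+tv$. It carries a reference phase $\phi^0$, which is a smooth solution of $\d_t\phi^0+\frac12|\nabla\phi^0|^2=0$ near the ray, with $\nabla\phi^0=v$ on it. Along the ray, the Hessian $H=\nabla^2\phi^0$ solves $\dot H=-H^2$. Rays and reference phases are fixed up to smooth perturbations of size $O(\mu)$. A \emph{beam} is a function
\[
 \alpha e^{i\phi/h^2},\quad\alpha=\O(1),\quad\phi=\phi^0+\O(h/\mu),
\]
with $\alpha$ supported within $C\mu$ of the ray. When $\phi^0$ is quadratic in $x$, the beam is \emph{flat on $\Omega$ with density $\rho$} if
\[
 \alpha=\sqrt{\rho(t)}+\O(\mu^{1/2})\quad\text{on }x(t)+\mu\Omega(t).
\]
Here $\Omega(t)$ is transported by $\dot y=Hy$ and $\rho(t)|\Omega(t)|$ is constant, so it suffices to specify $\Omega$ and $\rho$ at one time.

\subsection{Away from resonance}
Given phases $\phi=(\phi_1,\dots,\phi_J)$, we look for a finite sum $u=\sum a_\m e^{i\m\cdot\phi/h^2}$, over $\m\in\Z^J$ with $\sum m_j=1$. Equation \eqref{eq:semi} holds if
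\begin{equation}\label{eq:modes}
 h^{-2}D_\m a_\m+iT_\m a_\m=\frac ghN_\m(a),
\end{equation}
where $N_\m$ is the corresponding coefficient of the nonlinearity, and
\[
 D_\m=-\m\cdot\d_t\phi-\frac12|\m\cdot\nabla\phi|^2,\quad
 T_\m=\d_t+(\m\cdot\nabla\phi)\cdot\nabla+\frac12\m\cdot\Delta\phi-\frac{ih^2}2\Delta .
\]
We take $\phi_j=\hat\phi_j+h\vartheta_j$, where $\hat\phi_j=\phi_j^0+\O(h/\mu)$ solves the eikonal equation exactly. Data of this form do give such solutions, by the method of characteristics, because $h\mu^{-5}\to0$. Hats denote quantities computed with $\hat\phi$. Let $\TT_j$ be a tube of width $O(\mu)$ made of characteristics of $\hat\phi_j$, and $\TT_\m=\bigcap_{m_j\ne0}\TT_j$. With $(\mathbf e_j)$ the basis of $\Z^J$, we write $\alpha_j=a_{\mathbf e_j}$, and $b_\m$ for the other coefficients.

We need two types of regions:
\begin{itemize}
\item[(a)] a bounded time interval; we then set $d=1$, $w=\mu^2$ and $\O^*=\O$;
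\item[(b)] a region $hS_1\le d\le C\mu$, where $d=t-t_\Sigma(x)$, $\nabla t_\Sigma=\O(\mu)$ and $\nabla^2t_\Sigma=\O(1)$. We then set $w=\min(d,\mu^2)$, and $f=\O^*(\epsilon)$ means $|\d_d^j\d_x^\alpha f|\le C_{j\alpha}\epsilon w^{-j}\mu^{-2|\alpha|}$ in the coordinates $(d,x)$. The weight $\epsilon$ may depend on $d$.
\end{itemize}
In both cases, let $\eta=gh/w$.

\begin{lemma}\label{lem:outer}
Assume that $1/\hat D_\m=\O^*(1/d)$ on $\TT_\m$ for each $\m\notin\{\mathbf e_1,\dots,\mathbf e_J\}$. On the initial surface, prescribe $\vartheta_j=\O(gd)$, and prescribe $\alpha_j+\sum_\m c_{j\m}b_\m$ to be a function $\O(1)$ supported inside $\TT_j$. Here $c_{j\m}=\O(1)$, and $c_{j\m}=0$ unless $\TT_\m\subset\TT_j$ on that surface. Then there is an approximate solution, with $a_\m$ supported in $\TT_\m$, such that
\[
 \alpha_j=\O^*(1),\quad\vartheta_j=\O^*(gd),\quad b_\m=\O^*(\eta),\quad\hat T_{\mathbf e_j}\alpha_j=\O^*(g^2\eta/w).
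\]
A negligible change of the data changes it negligibly.
\end{lemma}

\begin{proof}
Write $b=b^1+b^2$, with $b^1_\m=ghN_\m(\alpha,0)/D_\m$. The nonlinearity is gauge invariant and has real coefficients, so
\[
 N_{\mathbf e_j}(\alpha,0)+\d_bN_{\mathbf e_j}(\alpha,0)b^1=V_j\alpha_j,
\]
where $V_j$ is a real polynomial in the $|\alpha_l|^2$ and the $gh/D_\m$. We put this term into the phase by requiring $D_{\mathbf e_j}=ghV_j$. It is then enough to solve
\begin{equation}\label{eq:scheme}
\left\{
\begin{aligned}
 &(\d_t+\nabla\hat\phi_j\cdot\nabla)\vartheta_j=-gV_j-\tfrac h2|\nabla\vartheta_j|^2,\\
 &\hat T_{\mathbf e_j}\alpha_j=(\hat T_{\mathbf e_j}-T_{\mathbf e_j})\alpha_j-\tfrac{ig}h\big(N_{\mathbf e_j}(\alpha,b)-V_j\alpha_j\big),\\
 &b^2_\m=D_\m^{-1}\big(gh(N_\m(\alpha,b)-N_\m(\alpha,0))-ih^2T_\m b_\m\big).
\end{aligned}
\right.
\end{equation}
We iterate, inserting the previous iterate in the right-hand sides and in the terms $c_{j\m}b_\m$. This preserves the supports, and each iterate has finitely many nonzero coefficients.

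Suppose $\alpha=\O^*(1)$, $\vartheta=\O^*(gd)$ and $b^2=\O^*(\eta^2)$. A derivative in $(t,x)$ costs $1/w$, so $D_\m-\hat D_\m=\O^*(\eta d)$. Hence $1/D_\m=\O^*(1/d)$ and $b^1=\O^*(\eta)$. The three right-hand sides are $\O^*(g)$, $\O^*(g^2\eta/w)$ and $\O^*(\eta^2)$ respectively. Both $g^2\eta$ and the integral of $g^2\eta/w$ along characteristics are bounded by a multiple of
\[
 \epsilon_0=g^3\big(S_1^{-1}+h\mu^{-4}\big)\le\lambda^{-c/2}.
\]
So the assumed bounds are reproduced.

Now let two iterates differ by $\epsilon_1$, $\epsilon_2gd$ and $\epsilon_3\eta^2$ in $\alpha$, $\vartheta$ and $b^2$. The same estimates show that the next two iterates differ in the same way, with
\[
 \epsilon_1'=\epsilon_0(\epsilon_1+\epsilon_2+\epsilon_3)\quad;\quad\epsilon_2'=\epsilon_3'=\epsilon_1+\epsilon_0(\epsilon_2+\epsilon_3).
\]
Two steps therefore gain a factor $\epsilon_0$, and the error becomes negligible after finitely many steps. Applied to two solutions of \eqref{eq:scheme}, this also proves the last assertion.
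\end{proof}

The lemma propagates a single beam. It also lets two beams with distinct velocities cross, since $\hat D_{(j,1-j)}=\frac12j(1-j)|\nabla\hat\phi_1-\nabla\hat\phi_2|^2$. In both cases the phases change by $\O(gh)$, and the amplitudes are transported up to $\O(h\mu^{-6})$. In particular, flatness is preserved, on any slightly smaller set.

\subsection{Through resonance}
A \emph{collision} consists of four rays through a point $(t_0,x_0)$. Rays $1$ and $2$ are the \emph{parents}, ray $3$ is the \emph{signal}, and ray $4$ is the \emph{idler}. The vectors $q_1=v_3-v_1$ and $q_2=v_3-v_2$ are nonzero, and
\[
 q_1\cdot q_2=0\quad;\quad v_4=v_1+v_2-v_3 .
\]
The collision is \emph{admissible} if $\phi^0_1,\phi^0_2,\phi^0_3$ are quadratic, and their Hessians at $t_0$ satisfy
\begin{equation}\label{eq:adm}
 (H_3-H_1)q_2+(H_3-H_2)q_1=0\quad;\quad\kappa:=q_1\cdot(H_1+H_2)q_2\ne0 .
\end{equation}
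These conditions say that the function
\begin{equation}\label{eq:mismatch}
 -(\nabla\phi^0_3-\nabla\phi^0_1)\cdot(\nabla\phi^0_3-\nabla\phi^0_2)
\end{equation}
has differential $\kappa\,dt$ at $(t_0,x_0)$. Its zero set $\Sigma^0$ is thus tangent to $\{t=t_0\}$. We define $\phi^0_4$ as the solution of the eikonal equation which agrees to first order with $\phi_1^0+\phi_2^0-\phi_3^0$ on $\Sigma^0$. Then
\begin{equation}\label{eq:Phi0}
 \phi^0_1+\phi^0_2-\phi^0_3-\phi_4^0=-\frac\kappa2(t-t_0)^2+O\big(|t-t_0|^3+|x-x_0|^3\big),
\end{equation}
and in particular $H_4=H_1+H_2-H_3$ at $t_0$.

We also allow a \emph{multiple collision}. Two parents with velocities $v\pm\xi_0$ then produce signals $v+\xi_i$ and idlers $v-\xi_i$, for $1\le i\le i_0$, at time $t_0$ and at points $x_0+O(\mu)$. Velocities are read at $x_0$. We require that $|\xi_i|=1$, that all Hessians be equal to the same $H$, and that, in the limit $\mu=0$,
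\begin{equation}\label{eq:generic}
\begin{gathered}
 \Big|\sum_{i\ge0}n_i\xi_i\Big|\ne1\quad\text{for all integers with }\sum|n_i|\ge2,\\
 \text{the }\kappa_i=2(\xi_i\cdot H\xi_i-\xi_0\cdot H\xi_0),\ i\ge1,\text{ are rationally independent.}
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:coll}
Consider an admissible collision, bounded open sets $\Omega_3\Subset\Omega_3'\Subset\Omega$, and numbers $0<\rho_3<\rho_2<\delta_0\rho_1$. Sets and densities refer to time $t_0$. Let $\epsilon>0$ be small and $A_0$ large. Suppose that the two incoming beams are flat on $\Omega$, with densities within $\epsilon$ of $\rho_1$ and $\rho_2$.

Then their sum extends to an approximate solution which, for $t\ge t_0+C\mu$, is a sum of four beams. The signal is supported in $\Omega_3'$, and is flat on $\Omega_3$ with a density $\rho$ within $\epsilon$ of $\rho_3$. More precisely, near $t_0$,
\begin{equation}\label{eq:out}
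\begin{gathered}
 |\alpha_3|^2\le2\rho_2,\quad\nabla\alpha_3=\O(\mu^{-5/3}),\quad\phi_3=\phi_3^0+\O(gh),\\
 \alpha_3=\sqrt{\rho(t)}+\O(\mu^{2/3})\text{ on }x(t)+\mu\Omega_3(t).
\end{gathered}
\end{equation}
The same holds for a multiple collision, if the sets $\Omega_3'$ of the various signals, measured from $x_0$, have disjoint closures.
\end{proposition}

\begin{proof}
\emph{Step 1: the resonant surface.} Let $\tilde u$ be the two-beam solution given by Lemma~\ref{lem:outer} on an interval around $t_0$, with phases $\tilde\phi_1,\tilde\phi_2$. Let $\Sigma=\{t=t_\Sigma(x)\}$ be the zero set of \eqref{eq:mismatch} with $\tilde\phi_1,\tilde\phi_2$ in place of $\phi^0_1,\phi^0_2$. It is $\O(h\mu^{-3})$-close to $\Sigma^0$, so it is as in (b) for $|x-x_0|\le C\mu$.

Let $\hat\phi_3=\phi^0_3$. Let $\hat\phi_1,\hat\phi_2,\hat\phi_4$ be the solutions of the eikonal equation which are close to the reference phases and equal to $\tilde\phi_1$, $\tilde\phi_2$, $\tilde\phi_1+\tilde\phi_2-\phi_3^0$ on $\Sigma$. Set $\m_*=(1,1,-1,-1)$ and $\Phi=\m_*\cdot\hat\phi$.

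The $\tilde\phi_j$ solve the eikonal equation up to $\O(gh)$, and $\nabla t_\Sigma=\O(\mu)$. Hence, on $\Sigma$, we have $\nabla(\tilde\phi_j-\hat\phi_j)=\O(gh\mu)$, and then $\Phi=0$ and $\nabla_{t,x}\Phi=\O(gh\mu)$. With \eqref{eq:Phi0}, this gives
\begin{equation}\label{eq:div}
 \hat D_{\mathbf e_j+l\m_*}=-l(\d_t+\nabla\hat\phi_j\cdot\nabla)\Phi-\frac{l^2}2|\nabla\Phi|^2=\big(l\kappa+\O(\mu)\big)d+\O(gh\mu).
\end{equation}
Every $\m$ is congruent modulo $\m_*$ to some $(m_1,m_2,1-m_1-m_2,0)$. At the collision point, its divisor tends to
\[
 \tfrac12m_1(1-m_1)|q_1|^2+\tfrac12m_2(1-m_2)|q_2|^2,
\]
which vanishes only for $m_1,m_2\in\{0,1\}$. So each divisor not listed in \eqref{eq:div} stays away from zero.

\emph{Step 2: the layer.} For $x\in x_0+\mu\Omega_3'$, use the variables $S=d/h$ and $\tau=gS$, with $A\tau_0\le\tau\le gS_1+1$. Use only the three phases $\hat\phi_1,\hat\phi_2,\hat\phi_3$. Call $a_1,a_2,a_3$ their coefficients, and $a_4$ the coefficient of $\hat\phi_1+\hat\phi_2-\hat\phi_3$.

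In these variables, $hT_\m$ equals $\d_S$ up to a term $\O(\mu)\d_S$ and an operator of order two with coefficients $\O(h)$. By \eqref{eq:div}, the divisor of $a_4$ is $h(\kappa S+\O(\mu S_1))$. So \eqref{eq:modes} consists of the equations
\[
 a_\m=h\hat D_\m^{-1}\big(gN_\m(a)-ihT_\m a_\m\big)
\]
for the nonresonant coefficients, and of a perturbation of \eqref{eq:ode} for $a_1,\dots,a_4$. Each term of this perturbation contains a nonresonant coefficient, a factor $\O(\mu S_1)$ without $x$-derivative, or a factor $\O(h)$.

Let $p(x)$ be the pair of principal coefficients of $\tilde u$ at $\tau=A\tau_0$. The equation for $\tilde\phi_j$ gives
\begin{equation}\label{eq:rot}
 (\tilde\phi_j-\hat\phi_j)/h^2=-\tau V_j^0(|p_1|^2,|p_2|^2)+\O(\mu S_1^2),\quad j=1,2,
\end{equation}
with fixed polynomials $V_j^0$. Using the phase symmetries with constant angles, we may assume that $p=p^0+\O(A\mu^{1/2})$, where $p^0$ has constant positive components. At $\tau=A\tau_0$ we prescribe
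\[
 (a_1,\dots,a_4)=\big(p_1,p_2,e^{-A\beta+i\chi},e^{-A\beta-i\chi+i\theta_0}\big).
\]
The constants come from Lemma~\ref{lem:ode}, applied with $(\rho_2+\rho_3)/2$ in place of $\rho_3$. The functions $\beta(x)\in[\beta_1,\beta_2]$ and $\chi(x)$ are chosen in Step~4. For now, we only assume that $z=(p,\beta,\chi)$ satisfies $\nabla z=\O(S_1^C\mu^{-3/2})$, and that $\beta=\beta_2$ near the lateral boundary.

Let $a^0(\tau;z)$ be the solution of \eqref{eq:ode} with these data. Since $e^{o(A)}\le S_1$, Lemma~\ref{lem:ode}(3) and Duhamel's formula bound its $l$-th derivative in $z$ by $C_lS_1^{Cl}$ in the norm $|\cdot|_\tau$. We work in the class of families such that
\[
 |\d_\tau^j\d_x^\alpha a_\m|\le C_{j\alpha}S_1^j\mu^{-2|\alpha|}W_\m,
\]
where $W_\m=|a_3^0(\tau;z(x))|$ if $m_3$ is odd, and $W_\m=1$ otherwise. The equations respect these weights, because every term in an odd equation contains an odd coefficient.

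The function $a^0(\tau;z(x))$ belongs to this class, and its $x$-derivatives satisfy the bounds with an extra factor $\mu^{1/3}$. Consequently, the linearization of \eqref{eq:ode} at $a^0$ can be solved in the class with a loss $S_1^C$ which is independent of the number of derivatives. Iterating gains a factor $\mu S_1^C$ at each step. We obtain an approximate solution which differs from $a^0$ by a term of size $\mu S_1^C$ in the class.

The same iteration, applied to a difference, gives uniqueness up to negligible errors. On an interval of length one in $\tau$, this needs no weights, only Gronwall's lemma. Take $A_0$ so large that $e^{-A\beta_1}$ is negligible. Then our solution differs negligibly from $\tilde u$ for $\tau\le A\tau_0+1$. The same is true near the lateral boundary: there the odd coefficients are negligible by Lemma~\ref{lem:ode}(2), and the even ones solve the same problem as those of $\tilde u$. We glue our solution to $\tilde u$ in these two regions.

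\emph{Step 3: leaving the layer.} By Step~1, Lemma~\ref{lem:outer} applies with four phases in the region $hS_1\le d\le C\mu$. On $d=hS_1$, take $\vartheta_j=(\tilde\phi_j-\hat\phi_j)/h$ for $j=1,2$, and $\vartheta_3=\vartheta_4=0$. Outside $x_0+\mu\Omega_3'$, take the amplitudes of $\tilde u$.

Inside this set, substitute $\hat\phi_4=\hat\phi_1+\hat\phi_2-\hat\phi_3-\Phi$. On $d=hS_1$, the functions $\vartheta_j/h$ and $\Phi/h^2$ are constant up to $\O(\mu^{1/3})$. So for $gS_1\le\tau\le gS_1+1$, the four-phase expansion becomes a three-phase expansion in the unweighted class of Step~2. We require that its four resonant coefficients equal $a_1,\dots,a_4$ at $\tau=gS_1$. This is an initial condition of the type allowed in Lemma~\ref{lem:outer}. By uniqueness, the two solutions can be glued. For $d\ge C\mu$ the tubes are disjoint, and four beams remain.

\emph{Step 4: choice of the seed.} For $S_1\le S\le1/\mu$, compare \eqref{eq:scheme} with the following simplified scheme. Replace $h$ times each transport operator by $\d_S$, and drop $\gamma$ and $h|\nabla\vartheta_j|^2$. Replace $D_\m/h$ by $l\kappa S-\m\cdot\d_S(\vartheta/h)$ if $\m=\mathbf e_j+l\m_*$, and $1/D_\m$ by zero otherwise. As data, use $a^0(gS_1;z)$, the main term of \eqref{eq:rot}, and $\Phi/h^2=-\kappa S_1^2/2$.

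The terms discarded in this way have relative size $\O^*(\mu S_1^C)$, and the simplified scheme involves $x$ only through $z$. By induction on the iterates,
\[
 \alpha_3=F(z(x))+\O(\mu S_1^C)\quad\text{at }S=1/\mu .
\]
The function $F$ does not depend on the choice of $\beta(\cdot)$ and $\chi(\cdot)$, and
\[
 |\d_z^lF|\le C_lS_1^{Cl},\quad F=a_3^0(gS_1;z)+o(1),\quad F(p,\beta,\chi)=e^{i\chi}F(p,\beta,0).
\]
For $S\ge1/\mu$, Lemma~\ref{lem:outer} shows that $\alpha_3$ is transported up to $\O(g^3\mu)$.

By Lemma~\ref{lem:ode}, $|F(p^0,\beta,0)|^2$ goes from above $\rho_3+2\epsilon$ to $o(1)$ as $\beta$ runs over $[\beta_1,\beta_2]$. By the mean value theorem, there is $\beta^0$ at which it takes a value $\rho$ within $\epsilon$ of $\rho_3$, with a derivative of size at least $\epsilon/\beta_2$. The implicit function theorem gives $\beta(p)$ and $\chi(p)$, for $|p-p^0|\le S_1^{-C}$, such that
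\[
 F(p,\beta(p),\chi(p))=\sqrt\rho .
\]
Their $l$-th derivatives are bounded by $C_lS_1^{Cl}$. Take $\chi=\chi(p(x))$. Take $\beta=\beta(p(x))$ near $x_0+\mu\overline\Omega_3$, and join this function to $\beta_2$ by a cut-off at scale $\mu$. The assumptions of Step~2 hold, and \eqref{eq:out} follows.

\emph{Step 5: multiple collisions.} For each signal, $\Sigma^0$ is $\{t=t_0\}$, so the surfaces $\Sigma$ can be patched into one. Steps~2 and~4 are performed separately on each set $\Omega_3'$, and only the divisors remain to be checked.

Let $n_i$ be the difference of the components of $\m$ on the beams $v+\xi_i$ and $v-\xi_i$. Then $\hat D_\m$ tends to $\frac12(1-|\sum n_i\xi_i|^2)$. By \eqref{eq:generic}, this vanishes only if $\m=\mathbf e_j+\sum l_i\m_{*,i}$, where $\m_{*,i}$ is the vector $\m_*$ of the $i$-th signal. In that case $\hat D_\m=d\sum l_i\kappa_i+\O(\mu^2)$, which suffices for $d\ge c'\mu$ by \eqref{eq:generic}. For $d\le c'\mu$, with $c'$ small, tubes issued from different sets $\Omega_3'$ are disjoint, and \eqref{eq:div} applies.
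\end{proof}

\begin{remark}\label{rem:loss}
The number of iterations depends only on $M$ and $p_0$, and each uses at most two derivatives. So the estimates of order $j$ in this section require the hypotheses only up to order $j+r$, where $r$ \emph{does not depend on $j$}.
\end{remark}

\section{A self-reproducing system of collisions}\label{sec:net}

This section is purely geometric. A \emph{network} is a finite family of rays, each of which is either given initially, or born at a collision as a signal or an idler. All rays, including parents, continue until the final time. We require that no additional ray pass through a collision point, and that no other point belong to three rays. The results of \S\ref{sec:wkb} then cover all the encounters between beams.

We first distribute beams from finitely many points to an open set of lines. Fix twelve \emph{sources} $(0,z_l)$ and twelve unit spheres $\mathbb S_l$ of velocities. A \emph{relay} is a network in which a signal and an idler, with antipodal velocities on $\mathbb S_l$, leave each source. The signals are then combined in pairs, by eleven collisions, until one signal remains: the output.

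\begin{lemma}\label{lem:relay}
For suitable $z_l$ and $\mathbb S_l$, there is a relay $\mathcal N_0$ with output $\{x=0\}$, born at $t=4$, whose rays meet only at sources and collisions. Every line $\Gamma$ close to $\{x=0\}$ is the output of a relay close to $\mathcal N_0$, which can be chosen so that:
\begin{enumerate}
\item its velocities at the sources avoid given null subsets of the $\mathbb S_l$;
\item its rays other than $\Gamma$ avoid finitely many given points other than the sources, and its collision points avoid finitely many given lines other than $\Gamma$.
\end{enumerate}
If the $z_l$ and the centers of the $\mathbb S_l$ are moved by $O(\mu)$, this relay can be modified by $O(\mu)$ without changing $\Gamma$.
\end{lemma}

\begin{proof}
We start with a block having three sources, located at $e_1$, $-e_1$ and $e_2+2e_3$, all emitting at speed one. For small $y\perp e_1$, signals from $\pm e_1$ meet at $y$ at time $t=\sqrt{1+|y|^2}$. They produce a signal with any velocity $u$ such that $|tu-y|=1$; we take $u$ close to $e_2$. This ray crosses transversally the cone swept by the third source, near $(2,e_2)$. There it meets a signal with velocity $\xi$ close to $-e_3$. The second collision produces any velocity $v$ with $(v-u)\cdot(v-\xi)=0$; we take $v$ close to $0$. For $y=0$, $u=e_2$ and $v=0$, the ten rays are
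\begin{gather*}
 \pm(1-t)e_1,\quad\pm(1+t)e_1,\quad\pm(t-1)e_2,\\
 e_2+(2\pm t)e_3,\quad e_2,\quad(t-1)e_2+(2-t)e_3,
\end{gather*}
and they have no other intersections.

The map from $(y,u,v)$ to the last signal is a submersion onto the lines near $\{x=e_2\}$. Indeed, such a line determines $v$, its intersection $(t_1,x_1)$ with the cone, and $\xi$. With $u=(x_1-y)/(t_1-t)$, it remains to solve
\[
 |tu-y|^2=1\quad;\quad(v-u)\cdot(v-\xi)=0
\]
for $y$. At the base point, the differentials of these two functions are $-4\,dy_2$ and $dy_3$. The implicit function theorem applies, and it also allows the sources and the spheres to move. The velocity at each source is a submersive function of the parameters: for the first two because $y$ is free, and for the third because $(t_1,x_1)$ is free on the cone. Each ray of the block can be turned about its starting point, and each collision point moves in at least two dimensions. So almost every block satisfies (1) and (2).

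Now produce $\{x=0\}$ by a collision at $t=4$, and each of its parents by a collision at $t=3$. Produce each of the four resulting parents by a copy of the block, transformed by a rigid motion and a Galilean boost. Rotate each newly attached part generically about the ray that it produces. Since $n\ge3$, this removes all accidental intersections, and defines $\mathcal N_0$.

Let $\Gamma$ be fixed. Any one of the four block outputs can be prescribed freely: join one of its points near $t=3$ to a point of $\Gamma$, and complete the two rectangles. So the relays with output $\Gamma$ project submersively onto the parameters of each block. The last three collision points, and the rays through them other than $\Gamma$, can be moved as well. Almost every such relay has the required properties.
\end{proof}

Through each source, draw two lines with generic antipodal velocities on $\mathbb S_l$. These $24$ \emph{incoming rays} have nonzero velocities, and create no new intersection. Fix a generic symmetric matrix $H_0$ with spectrum in $(-\frac1{100},-\frac1{200})$, and set
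\[
 H(t)=(H_0^{-1}+t)^{-1},\quad t<100 .
\]
Unless otherwise stated, rays carry quadratic phases with Hessian $H(t)$. For such rays, \eqref{eq:adm} reduces to $q_1\cdot H(t)q_2\ne0$. By genericity, this holds at all the collisions of $\mathcal N_0$, and $H_0$ is not scalar.

Fix $\delta>0$ such that Lemma~\ref{lem:relay} applies to all lines of speed at most $\delta$ passing within $\delta$ of $(5,0)$. For $\delta$ small, the collisions of these relays are admissible, and their rays other than the output stay at a fixed distance from $(5,0)$.

Let $K\to\infty$, and let $\ell$ and $R$ depend on $K$, with $R\to\infty$ and $R\ell\to0$. Introduce
\begin{equation}\label{eq:prime}
 t=5+\frac\ell Kt',\quad x=\ell x'\quad;\quad H'(t)=\frac K\ell H(t').
\end{equation}
The \emph{outgoing rays} are the incoming rays drawn in the variables $(t',x')$. They carry the Hessian $H'$, and we follow them until $t'=-1$.

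\begin{lemma}\label{lem:net}
For $K$ large, there is a network on $-1\le t\le5+10\ell/K$, issued from the incoming rays and with admissible collisions, such that the following holds with constants independent of $K$, $\ell$ and $R$.
\begin{enumerate}
\item Each source is a multiple collision with at most $CK^2$ signals.
\item The outgoing rays are signals born at $t'=-R$. Every other signal is a parent exactly once, and only signals and incoming rays are parents.
\item A chain of signals leading from a source to an outgoing ray goes through at most $CK^2$ collisions, and enters at most seven of them as first parent. Its Hessian is $H$ until a time arbitrarily close to $t'=-R$.
\item All reference phases remain smooth near their rays, and all rays stay in $\{|x|\le C\}$. The rays which are not outgoing satisfy $|x'|\ge R/C$ for $|t'|\le10$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work backwards from each outgoing ray. Let $Kw$ be its velocity.

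\emph{Focusing.} At $t'=-R$, the matrix $B=H'-H$ is negative definite, since $H'\sim-K/(R\ell)$. Choose $q_1\perp q_2$ of almost equal lengths, with $q_1+q_2$ close to $Kw$ and $q_1\cdot H'q_2\ne0$. The parents and the idler then have speeds at most $\frac34K|w|$. Give the parents the Hessians
\[
 H_1=H+\frac{Bq_2\otimes Bq_2}{q_2\cdot Bq_2}\quad;\quad H_2=H+\frac{Bq_1\otimes Bq_1}{q_1\cdot Bq_1}.
\]
Then $H_1q_2=H'q_2$ and $H_2q_1=H'q_1$, so \eqref{eq:adm} holds with $\kappa=2q_1\cdot H'q_2$. By the Cauchy--Schwarz inequality, $H'\le H_j\le H$. The idler has Hessian $H_1+H_2-H'\ge H'$.

The equation $\dot H=-H^2$ preserves the order and the rank of differences. So slightly earlier, $H_j-H$ is still nonpositive and of rank one. Produce each of these two parents at such a time, from parents with Hessian $H$, by a rectangle with short sides such that $q_1+q_2\in\ker(H_j-H)$. This gives the first condition in \eqref{eq:adm}. The second holds for a generic choice of the other diagonal, because $H$ is not scalar. The idler has Hessian $2H-H_j\ge H$.

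\emph{Acceleration.} We are left with four rays of Hessian $H$ and speed at most $\frac45K|w|$. If such a ray has a velocity $v$ with $|v|>\delta$, choose $\xi\perp v$ with $|\xi|=\delta/2$. Let $q_1=v-\xi$, and let $q_2$ be the projection of $\xi$ onto $q_1^\perp$. We produce the ray, slightly earlier, from a first parent with velocity $\xi$ and a second parent with velocity $v-q_2$. The idler has velocity $\xi-q_2$, and
\[
 |v-q_2|^2=|v|^2-|q_2|^2\le|v|^2-\delta^2/5 .
\]
Repeat this with the second parent. After at most $CK^2$ steps, its speed is at most $\delta$.

In all these steps, we perturb generically the velocities of the parents and, except at $t'=-R$, the collision times. This ensures that $\kappa\ne0$, and avoids triple points and unwanted rays through collision points. All these collisions can be placed in an arbitrarily short time interval.

\emph{Supply.} At most $CK^2$ rays remain to be produced. They have speed at most $\delta$, and pass within $CR\ell$ of $(5,0)$. We attach a relay to each of them in turn. By Lemma~\ref{lem:relay}(2), the result is still a network. Suppose that the directions $\xi_i$ already used at a source are rationally independent and satisfy \eqref{eq:generic}. Keeping these properties excludes only a null set for the next direction, so Lemma~\ref{lem:relay}(1) applies. This proves (1), (2) and (3).

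Every Hessian is at least $H'$ at $t'=-R$, and $H'$ is finite for $t'<100$. So no phase develops a caustic. The rays used to focus and accelerate the outgoing ray with velocity $Kw$ lie at $x'=-Rw+O(1)$ at time $t'=-R$. In the primed variables their speed is at most $\frac45|w|$, so $|x'|\ge\frac15R|w|-C$ for $|t'|\le10$. The other rays stay away from $(5,0)$. This proves (4).
\end{proof}

\section{End of the proof of Theorem~\ref{theo:main}}

\begin{proof}[Proof of Theorem~\ref{theo:app}]
\emph{Step 1: scaling.} With $c_0$ small and $C_0$ large, set
\[
 \theta=\frac{4\si+3}{2n\si-1},\quad\ell=c_0K^{-\theta},\quad D=\Big(\frac{K^3}\ell\Big)^{1/(2\si)},\quad R=C_0D^{1/n}.
\]
The change of unknown $u(t,x)=\sqrt D\,u'(t',x')$, with \eqref{eq:prime}, transforms \eqref{eq:semi} into the same equation with parameters
\[
 h'=h/\sqrt{K\ell},\quad g'=g,\quad\gamma'=\gamma/D .
\]
Phases are related by $\phi=K\ell\phi'$, in agreement with the definition of the outgoing rays. The inequality $\theta<1$ is equivalent to $\si>2/(n-2)$. It ensures that $h'\le h$ for large $K$. Moreover,
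\begin{equation}\label{eq:mass}
 D\ell^n=c_1K^{-2}\quad;\quad(R\ell)^n=C_0^nc_1K^{-2},\quad\text{where }c_1=c_0^{n-1/(2\si)} .
\end{equation}
So Lemma~\ref{lem:net} applies.

\emph{Step 2: densities and sizes.} At each source, we want the two incoming beams to be flat on the unit ball, with densities close to $1$ and $\delta_0/2$. We want the outgoing beams to have the same densities in the primed variables, to be flat on the ball of radius $2$, and to be supported in the ball of radius $5/2$, all at time $t'=0$. At their birth, and in the unprimed variables, this means densities at most $CDR^{-n}=CC_0^{-n}$, and sets contained in a ball of radius $CR\ell$.

Go backwards through the network. If a signal is to have density $\rho$, assign the density $(1+K^{-2})\rho$ to its second parent, and $4\rho/\delta_0$ to its first parent. Dilate the sets by $1+K^{-2}$ at each collision. By Lemma~\ref{lem:net}(3), each signal leaving a source must have a prescribed density at most $CC_0^{-n}$, on a ball of radius $CR\ell$. Here $C$ is independent of $K$, $C_0$ and $c_0$.

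Fix $C_0$ so that these densities are less than $\delta_0/2$. By \eqref{eq:mass} and Lemma~\ref{lem:net}(1), we can then fix $c_0$, \emph{independently of $K$}, so that the unit ball contains disjoint translates of the doubles of all these balls. Translating them moves the starting points of the relays, and the centers of the spheres of velocities, by $O(\mu)$. We adjust the relays by the last part of Lemma~\ref{lem:relay}. Finally, since $k>1$, we can fix $K$ so large that
\begin{equation}\label{eq:gain}
 c_1K^{2k-2}\ge4 .
\end{equation}
The network is now fixed. Choose $\epsilon$ small enough for all its collisions.

\emph{Step 3: iteration.} Let $p_0$ and $M$ be given, and choose $A_0$ large enough for all the collisions. Since the number of stages will grow with $\lambda$, the constants must not deteriorate from one stage to the next.

Let $\|f\|_j=\max_{|\alpha|\le j}\mu^{2|\alpha|}\|\d_x^\alpha f\|_{L^\infty}$. Let $r$ be the total loss of derivatives through the network (Remark~\ref{rem:loss}), and let $j$ be large. Consider $24$ beams on the incoming rays at $t=-1$, whose supports are carried into the ball of radius $3$ at $t=0$. We call them \emph{prepared} if
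\[
 \|\alpha\|_{j+r}\le3,\quad\|\phi-\phi^0\|_{j+r}\le h/\mu,\quad\|\alpha-\sqrt{\rho(-1)}\|_{j+r}\le\mu^{1/2}.
\]
The last norm is taken on the set carried onto the unit ball, and $\rho(0)$ must be within $\epsilon$ of the value required in Step~2.

Starting from prepared beams, apply Lemma~\ref{lem:outer} and Proposition~\ref{prop:coll} along the network. By \eqref{eq:out}, the outgoing beams satisfy, at $t'=-1$ and in the primed variables,
\[
 |\alpha|\le2,\quad\|\mu^2\nabla\alpha\|_j\le C\mu^{1/3},\quad\|\phi-\phi^0\|_j\le Cgh',\quad\|\alpha-\sqrt{\rho(-1)}\|_j\le C\mu^{2/3},
\]
the last bound holding on their flat part. Convolve $\alpha$ and $\phi-\phi^0$, at scale $\mu^{2+1/(10r)}$, with a compactly supported kernel of integral one whose moments of orders $1$ to $j$ vanish. This restores $r$ derivatives at the cost of a factor $C\mu^{-1/10}$. The resulting beams are therefore prepared, if $\lambda$ is large. The convolution changes the beams by $O(\mu^{j/(20r)})$ in the norm $\|\cdot\|_{j/2}$. As $r$ does not depend on $j$, this is negligible for $j$ large, and we can glue.

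The construction can thus be repeated, with the same constants, as long as the semi-classical parameter is at least $\lambda^{-p_0}$. By Lemma~\ref{lem:net}(4), the beams left behind by one stage persist until the end of all later stages, and never meet them.

\emph{Step 4: conclusion.} Start from prepared beams with $h_0=1/\lambda$, and perform $J$ stages. We obtain an approximate solution $u$ on $[-1,t_J]$, with $4\le t_J\le6$, and $\|u(-1)\|_{H^s}\le C\lambda^{2s}$.

In the variables reached after $J$ stages, $u(t_J)$ becomes a function $f$ which contains prepared beams with parameter $h_J=\lambda^{-1}(K\ell)^{-J/2}$. On some ball $\mathcal B$ of radius $\mu/2$, we have $|f|\le3$ and $|\nabla f|\ge h_J^{-2}/C$. The interpolation inequality
\[
 \|\nabla f\|_{L^2(\mathcal B)}\le C\|f\|_{L^2(\mathcal B)}^{1-1/k}\|f\|_{\dot H^k(\R^n)}^{1/k}+C\mu^{-1}\|f\|_{L^2(\mathcal B)}
\]
gives $\|f\|_{\dot H^k}^2\ge\mu^nh_J^{-4k}/C$. By \eqref{eq:mass} and \eqref{eq:gain},
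\[
 \|u(t_J)\|_{\dot H^k}^2=(D\ell^{n-2k})^J\|f\|^2_{\dot H^k}\ge\mu^n\big(c_1K^{2k-2}\big)^J\ge\mu^n4^J .
\]

To return to the original equation, set
\[
 U(t,x)=B\,u\Big(\frac{\lambda^2t}{\ell_0^2}-1,\frac x{\ell_0}\Big),\quad\ell_0=\lambda^{-p_1},\quad B^{2\si}=g\lambda^3\ell_0^{-2},\quad T=(t_J+1)\frac{\ell_0^2}{\lambda^2},
\]
where $u$ is constructed with $\gamma/B^2$ in place of $\gamma$. Then $F_\gamma(U)=B\lambda^2\ell_0^{-2}Lu$, and
\[
 \|U(0)\|_{H^s}\le\lambda^{n+2}\ell_0^{s_c-s}\quad;\quad\|U(T)\|_{H^k}\ge(\ell_0\mu)^{n/2}2^J .
\]
Choose $p_1=(n+3)/(s_c-s)$, and then $J=\lceil C\log\lambda\rceil$ so that the last quantity is at least $\lambda$. This determines $p_0$. All the scaling factors are bounded by powers of $\lambda$ which do not depend on $M$. Hence $\|U\|_{C^m}\le\lambda^p$ and $\|F_\gamma(U)\|_{C^m}\le\lambda^{p-M}$, with $p$ independent of $M$. Since $M$ is arbitrary, Theorem~\ref{theo:app} is proved, and with it Theorem~\ref{theo:main}.
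\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
We first recall the weak--strong stability argument of M.~Struwe \cite{St}. Let $v\in C([0,T];H^\infty)$ be a solution, let $\psi=v+w$ be a weak solution, and write $f(z)=|z|^{2\si}z$. By convexity,
\[
 Y:=\mathcal E(\psi)-\mathcal E(v)-2\RE\langle i\d_tv,w\rangle+\|w\|_{L^2}^2\ge c\int\big(|w|^2+|w|^{2\si+2}\big)dx .
\]
The equations give
\[
 \frac d{dt}\RE\langle i\d_tv,w\rangle=-\RE\big\langle\d_tv,f(v+w)-f(v)-f'(v)w\big\rangle=O(Y),
\]
and likewise $\frac d{dt}\|w\|_{L^2}^2=O(Y)$. The energy inequality and Gronwall's lemma yield $Y(t)\le CY(0)$. Thus, if $\psi(0)\to v(0)$ in $X$, then $\psi(t)\to v(t)$ in $L^2$, uniformly over weak solutions.

Let $\mathcal U_l$ be the interior of the set of $\varphi\in X$ for which there is $t\in(0,1/l)$ such that every weak solution satisfies $\|\psi(t)\|_{H^{1+1/l}}>l$. By Baire's theorem, used as in \cite{CaGa}, it suffices to show that $\mathcal U_l$ is dense.

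Let $\varphi\in\mathcal S$, with local smooth solution $v$, and take $j$ large in Theorem~\ref{theo:main}. As $|y|\to\infty$, the function $v+\psi_j(\cdot,\cdot-y)$ solves \eqref{eq:nls} on $[0,t_j]$ up to an error which tends to zero in every Sobolev space. So for $|y|$ large, the datum $\varphi+\varphi_j(\cdot-y)$ has a smooth solution on $[0,t_j]$, whose $H^{1+1/l}$ norm at $t_j$ exceeds $l$. This norm is lower semicontinuous on $L^2$, so the datum belongs to $\mathcal U_l$ by the first part of the proof. It tends to $\varphi$ in $X$ as $j\to\infty$.
\end{proof}

\section{Final remarks}

Apart from the condition $n\ge3$ in \S\ref{sec:net}, supercriticality enters only through the inequality $\theta<1$. It expresses that a cascade at constant energy becomes more semi-classical at each stage. Each stage retains the fraction $c_1$ of the energy while it multiplies the frequency by $K$. The total loss is therefore an arbitrarily small power of the total gain in frequency.

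Theorem~\ref{theo:main} determines the loss of regularity on the whole interval $\sob\le s<s_c$. It does not improve \eqref{eq:AC} for $s<\sob$, where the energy of the data may be large and the exponent \eqref{eq:AC} is already below $1$. Nor does it cover the case $s_c\le1$. We do not determine the optimal exponent in these ranges.

Finally, each $\psi_j$ performs finitely many stages, and the correction of Proposition~\ref{prop:shadow} is adapted to the last of them. We do not claim that a single smooth datum leads to blow-up in every $H^k$, $k>1$.

\end{document}
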